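# An ordinal analysis of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define a primitive recursive linear order by two rules that add points to a finite partial order. We prove that its order type is the proof-theoretic ordinal of ZFC, and obtain a Gentzen-style consistency proof for ZFC. Other starting configurations give the ordinal of $n$-th order arithmetic for every $n\ge2$. We also prove that the order type of the Bashicu matrix system is the proof-theoretic ordinal of second-order arithmetic.

## 1. Introduction

The proof-theoretic ordinal $|T|$ of a theory $T$ is the supremum of the order types of the primitive recursive orders that $T$ proves to be well-orders. An order of type $|T|$ can be manufactured from a list of all $T$-proofs. An ordinal analysis asks instead for a combinatorial description that is independent of provability.

### Previous results

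Rathjen [7] analysed parameter-free $\Pi^1_2$-comprehension. Arai [1] gives an analysis of $\mathsf{KP}\omega+\Pi_N$-Collection, and in the limit of second-order arithmetic $\mathsf Z_2$. Towsner [10] has another approach to $\mathsf Z_2$. To my knowledge these are the strongest analyses available, and none covers full set theory with even the power set of $\omega$. Arai's treatment of ZF [2] gives a countable but non-recursive bound. Taranovsky [9] proposes recursive systems whose strength at this level is conjectural.

Carlson [4] proposed obtaining notations from finite patterns of elementary substructures, and conjectured such a description of $|\mathsf Z_2|$. Pure patterns of order 2 give $|\Pi^1_1\text{-}\mathsf{CA}_0|$ (Carlson and Wilken; see [11]). Hunter [6] proved that the related Bashicu matrix system BMS is well-ordered, and left open whether it reaches $|\mathsf Z_2|$.

### New results

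Let $\mathsf{ZFC}^-$ be ZFC without Power Set, formulated with Collection and the well-ordering principle. Put
$$T_m=\mathsf{ZFC}^-+\text{“}\mathcal P^m(\omega)\text{ exists”}\qquad(m\ge0).$$
It is classical that $T_m$ has the same $\Pi^1_1$ theorems as $(m+2)$-th order arithmetic: one codes sets by trees and passes to $L$.

Throughout, $T$ is **ZFC or one of the $T_m$**. Section 2 defines primitive recursive linear orders $O^n_T$ and their ordered sum $O_T=O^1_T+O^2_T+\cdots$. The definition does not mention formulas, proofs or truth.

**Theorem A.**

1. For each $n$, $T$ proves that $O^n_T$ is a well-order.
2. The order type of $O_T$ is $|T|$.
3. $\mathsf{ACA}_0$ proves that $O_T$ is a well-order if and only if every $\Pi^1_1$ sentence provable in $T$ is true.
4. $T$ proves the same arithmetical sentences as PA with transfinite induction along each $O^n_T$.
5. PRA proves that if $T$ is inconsistent, then $O_T$ has a primitive recursive infinite descending sequence.

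**Theorem B.** The order type of BMS is $|\mathsf Z_2|$. Over $\mathsf{ACA}_0$, BMS is well-ordered if and only if every $\Pi^1_1$ sentence provable in $\mathsf Z_2$ is true. In particular, $\mathsf Z_2$ does not prove that BMS is well-ordered.

Our notations are in Carlson's style. We do not translate them into collapsing functions or compute the ordinals of individual fragments. No result of [1] is used.

The well-foundedness proof in Section 3 extends Hunter's reflection argument. The main new step is in Section 6, which turns a finite refutation into a descending sequence. Its backtracking is related to Hilbert's substitution method, to Coquand's games [5], and to the realizer of Berardi, Bezem and Coquand [3].

## 2. The notation systems

Fix $n\geq1$. A **pattern** is a finite set of points with the following relations:

- strict partial orders ${<_0}\supseteq{<_1}\supseteq\dots\supseteq{<_n}$, where we write $<$ for $<_0$;
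- a set of **triples** $(a,b,t)$, each with $a<b<t$;
- a set of **pointers** $t\to d$, each with $d<t$.

A homomorphism is a map that preserves these relations. It need not be injective.

Two rules extend a pattern. After each application we close the orders under transitivity and the inclusions ${<_{j+1}}\subseteq{<_j}$. Each new point is given an old point as its **anchor**.

**Copy$(a,b,t,k)$.** This rule applies in two cases:

- $b=t$, $1\le k\le n$ and $a<_kt$;
- $(a,b,t)$ is a triple and $k=n$.

Let $I=\{x:x<t\}$. Call $x\in I$ *fixed* if $x<a$ or $x=b$, and put $h(x)=x$ for fixed $x$. For every other $x\in I$ add a new point $h(x)$. Its anchor is $a$ if $x<b$, and $t$ otherwise. Then:

- **(C1)** Add the $h$-image of every order relation, triple and pointer among points of $I$.
- **(C2)** For $x\in I$ and $j<k$: if $x<_jb$, add $h(x)<_ja$; if $x<_jt$, add $h(x)<_jt$.

**Count$(t,e)$.** This rule applies if $t\to d$ and $e<d$ for some $d$. Add one new point $t'$, with anchor $t$. Add $t'\to e$ and $t'<_nt$. For each old $x<_jt$, add $x<_jt'$.

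For example, Copy$(c,t,t,2)$ turns $c<_2s<_2t$ into $c'<_2s'<_1c<_2s<_2t$.

**Lemma 2.1.** Both rules produce patterns and leave $<$ unchanged on old points. In Copy, $h$ is injective, and $x<y\iff h(x)<h(y)$ for $x,y\in I$.

*Proof.* This is clear for Count. For Copy, extend the old order as follows, where $x,y\in I$ are not fixed and $z$ is old:

- $h(x)<h(y)$ iff $x<y$;
- $z<h(x)$ iff $z\le w<x$ for some fixed $w$;
- $h(x)<z$ iff the anchor of $h(x)$ is $\le z$.

These relations follow from those added by the rule, and they include all that it adds to $<$. They are transitive by three observations. A fixed point below $x$ is below the anchor of $h(x)$. A fixed point at or above that anchor must be $b$, and then $x<b$. If $x<y$, the anchor of $h(x)$ is at most that of $h(y)$. So the list describes the new order exactly, and the claims follow. ∎

### Seeds

Associate a word with $T$:
$$\mathsf{ZFC}:\quad c\,a_1b_1,\qquad\qquad T_m:\quad a_1b_1\cdots a_mb_m\,c.$$
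The **seed** is a $<$-chain consisting of the letters of this word, followed by points $t_1,\dots,t_n$. Its further relations are generated by:

- $c<_nt_1<_n\dots<_nt_n$;
- all triples $(a_i,b_i,t_j)$;
- all pointers $t_j\to d$, where $d$ is the last $b_i$.

The seed for $T_0$ has no triples or pointers.

### The order $O^n_T$

Start with the seed, linearly ordered by ${\lhd}={<}$, and proceed in rounds. In each round, list lexicographically all rule instances applicable at the start of the round, and perform them one after another. Insert new points into $\lhd$ immediately below their anchors. Points created together with the same anchor keep the $\lhd$-order of their originals.

Let $O^n_T$ be the union of these finite structures, ordered by $\lhd$. By the description in Lemma 2.1, $\lhd$ extends $<$. Number the points in order of creation. Two points are compared by running the construction until both exist, so $\lhd$ is primitive recursive, uniformly in $n$.

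**Lemma 2.2.** Let $P_0\subseteq P_1\subseteq\cdots$ be obtained from the seed by any sequence of rule applications. One can compute, step by step, compatible homomorphisms $P_s\to O^n_T$.

*Proof.* Start with the identity on the seed. Suppose $g$ is defined on $P_s$ and the next rule is Copy$(a,b,t,k)$, with map $h$. Take a round that begins after the images of all points and relations of $P_s$ are present. In that round Copy$(ga,gb,gt,k)$ is performed, with some map $h^*$. Put $g(hx)=h^*(gx)$. This is consistent because $g$ sends fixed points to fixed points, and it preserves the relations (C1) and (C2). Count is treated in the same way. ∎

## 3. Well-foundedness

Fix $n$. We argue in $T$ and work inside $L$, which satisfies $T$. Admissible ordinals are taken to be greater than $\omega$. Define:

- $\alpha\prec_0\beta$ iff $\alpha<\beta$. For $j\ge1$, $\alpha\prec_j\beta$ iff $\alpha<\beta$ and $L_\alpha\prec_{\Sigma_j}L_\beta$.
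- $H(\alpha,\beta,\tau)$ iff $\alpha\prec_n\beta<\tau$ and, for each $\Sigma_n$ formula $\theta$ with parameters in $\alpha\cup\{\beta\}$,
$$L_\tau\models\ \exists\eta<\beta\,\theta(\eta)\to\exists\eta<\alpha\,\theta(\eta).$$
- $E(\tau,\xi)$ iff, for each $\zeta<\xi$, the admissible $\tau'\prec_n\tau$ with $E(\tau',\zeta)$ are cofinal in $\tau$.

These predicates and admissibility are uniformly $\Delta_1$ over admissible levels of $L$. For $j\geq1$ and admissible $\tau$, the property "$\xi\prec_j\tau$" of $\xi$ is uniformly $\Pi_j$ over $L_\tau$, by the $\Sigma_j$ satisfaction predicate. Each $\prec_j$ is transitive, and
$$\alpha<\beta,\quad\alpha\prec_j\tau,\quad\beta\prec_j\tau\quad\Longrightarrow\quad\alpha\prec_j\beta.\tag{1}$$

A **realization** of a pattern is a map to admissible ordinals that sends $<_j$ to $\prec_j$, triples to $H$, and pointers to $E$.

**Lemma 3.1.** The seed has a realization.

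*Proof.* By reflection, $C=\{\tau>\omega:L_\tau\prec_{\Sigma_n}L\}$ is closed and unbounded. Its members are admissible. Let $(\gamma_\eta)$ enumerate it. Induction on $\xi$ shows that $E(\gamma_\eta,\xi)$ holds whenever $\eta$ is a positive multiple of $\omega^\xi$.

For ZFC, choose $c\in C$ and put $b_1=|c|^+$. For $T_m$, put $b_i=\aleph_i$ and choose $c\in C$ above them. Choose $t_1<\dots<t_n$ in $C$ above all these ordinals, with $E(t_j,d)$ if there are pointers.

Each $b_i$ is a successor cardinal. Take $X\prec L_\vartheta$, for a large limit ordinal $\vartheta$, of size less than $b_i$. Require that $X$ contain $b_i$ and all $t_j$, and that $X\cap b_i$ be an ordinal above $\omega$ and above the preceding letter $c$ or $b_{i-1}$, if there is one. Put $a_i=X\cap b_i$. Then $L_{a_i}\prec L_{b_i}$, and $H(a_i,b_i,t_j)$ holds for all $j$. ∎

**Lemma 3.2.** Every realization $g$ extends over an application of either rule.

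*Proof.* For Count$(t,e)$, use $E(gt,gd)$ to choose an admissible $\tau'\prec_ngt$ with $E(\tau',ge)$, above all $gx$ with $x<t$. Then apply (1).

For Copy$(a,b,t,k)$, consider the following statement. Its parameters are the $gx$ for fixed $x$.

> There are admissible ordinals $\xi_x$, for the non-fixed $x\in I$, which together with the parameters realize the pattern on $I$, and which satisfy $L_{\xi_x}\prec_{\Sigma_j}L$ whenever $x<_jt$ and $1\le j<k$.

This statement is $\Sigma_k$. It holds in $L_{gt}$, with witnesses $\xi_x=gx$.

If $b=t$, all parameters are below $ga$, so the statement holds in $L_{ga}$. Its witnesses there satisfy (C1) and (C2).

If $b<t$, add the condition that $\xi_x<\eta$ for all non-fixed $x<b$. The resulting statement holds in $L_{gt}$ for some $\eta<gb$. By $H(ga,gb,gt)$ it holds for some $\eta<ga$. The witnesses satisfy (C1) and the second half of (C2). The first half follows from (1) and $ga\prec_ngb$.

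In both cases put $g(hx)=\xi_x$. For fixed $x$, (C2) follows from (1). ∎

*Proof of Theorem A(1).* Choose $<_L$-least extensions at each step. This gives a map from $O^n_T$ to the ordinals that preserves $<$. Regard each new point as a child of its anchor. The resulting forest is well-founded, since every point is $<$ its anchor.

By construction, $\lhd$ is the Kleene–Brouwer order of this forest. Indeed, the descendants of a point form an interval immediately below it, and its children are ordered in type at most $\omega$. Hence $\lhd$ is a well-order. ∎

## 4. An auxiliary theory

Fix a primitive recursive linear order $\sqsubset$. We define a theory $U$ that interprets $T$ together with a $\sqsubset$-descending sequence.

The language of $U$ has the letters of the word for $T$ as constants. It also has a pairing symbol $\langle\cdot,\cdot\rangle$, symbols for $0$ and all primitive recursive functions, a unary function symbol $f$, and relations $=,N,<,\mathrm{Tr}$. A formula is **pure** if it contains none of $c,a_i,b_i$. For pure formulas we display all free variables. Call $x$ a *point* if $0<x$.

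The **base axioms** are the following universal statements:

- the equality axioms and injectivity of pairing;
- $N$ contains $0$ and all values of $f$ and of the primitive recursive symbols;
- the successor axioms and the defining equations of those symbols, on $N$;
- $N(x)\to f(x+1)\sqsubset f(x)$;
- $u<x\wedge x<y\to u<y$, and $\langle u,v\rangle<x\leftrightarrow u<x\wedge v<x$;
- $N(u)\wedge v<x\to u<x$, and $\mathrm{Tr}(x,u)\to u<x$.

**Normal formulas** are defined inductively. They have the form
$$\varphi=\exists\bar y\,(\lambda_1\wedge\dots\wedge\lambda_p\wedge\neg\varphi_1\wedge\dots\wedge\neg\varphi_q),$$
where $\bar y$ is nonempty, the $\lambda_i$ are literals, and the $\varphi_i$ are normal. Put $\operatorname{rk}\varphi=1+\max_i\operatorname{rk}\varphi_i$, with $\max\emptyset=0$. Atoms have rank $0$. We write $\varphi[\bar v]$ for the set of conjuncts, or their conjunction, with $\bar v$ substituted for $\bar y$. Using dummy quantifiers, every formula is equivalent to a normal one.

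The remaining axioms of $U$ are these.

**(Tr)** For pure normal $\varphi(x)$:
$$u<c\wedge\varphi(u)\to\mathrm{Tr}(c,\langle\ulcorner\varphi\urcorner,u\rangle),\qquad \mathrm{Tr}(c,\langle\ulcorner\varphi\urcorner,u\rangle)\to\exists\bar y<c\ \varphi(u)[\bar y].$$

**(Hull)** For pure $\theta$ and $(a,b)=(a_i,b_i)$:
$$p<a\wedge\exists y<b\,\theta(y,p,b)\to\exists y<a\,\theta(y,p,b).$$

**(Ind)** For atoms $\alpha(y)$, with parameters: $N(v)\wedge\alpha(0)\wedge\neg\alpha(v)\to\iota$, where
$$\iota=\exists y\,(N(y)\wedge\alpha(y)\wedge\neg\alpha(y+1)).$$

**(Min)** For $\Theta(y)=(0<y\wedge\alpha(y))$, with $\alpha$ as above: $v<d\wedge\Theta(v)\to\mu$, where $d$ is the last $b_i$ and
$$\mu=\exists y\,(\Theta(y)\wedge\neg\psi(y)),\qquad\psi(y)=\exists z\,(z<y\wedge\Theta(z)).$$

For $T_0$, (Hull) and (Min) are absent.

**Proposition 4.1.** If $T$ proves that $\sqsubset$ is a well-order, then $U$ is inconsistent.

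*Proof.* We argue in $U$.

**Reflection.** By (Tr) and pairing, for pure $\theta$,
$$\bar p<c\wedge\exists y\,\theta(y,\bar p)\to\exists y<c\ \theta(y,\bar p).\tag{2}$$
So a pure formula that holds for all arguments below $c$ holds for all arguments.

**Separation and Collection.** Write $u\mathrel\varepsilon s$ if $s=\langle x,\langle e,p\rangle\rangle$ and $\mathrm{Tr}(x,\langle e,\langle p,u\rangle\rangle)$ for some $x,e,p$. Note that $u\mathrel\varepsilon s$ and $s<y$ imply $u<y$. For pure $\theta$ and all $x,q$ we claim
$$\exists s\,\forall u\,\big(u\mathrel\varepsilon s\leftrightarrow u<x\wedge\theta(u,q)\big),\tag{3}$$
$$\exists y\,\big(x,q<y\ \wedge\ \forall u<x\,(\exists v\,\theta(u,v,q)\to\exists v<y\,\theta(u,v,q))\big).\tag{4}$$
It suffices to treat $x,q<c$. For (4), take $y=c$ and use (2). For (3), take $s=\langle c,\langle\ulcorner\varphi\urcorner,\langle x,q\rangle\rangle\rangle$. Here $\varphi(w)$ is a normal formula saying that $w$ has the form $\langle\langle x,q\rangle,u\rangle$ with $u<x$ and $\theta(u,q)$.

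The constants can now be substituted as parameters. Thus every definable class bounded by a point has a code $s$, and Collection holds for these classes. Bounded classes are closed under finite unions and products. The class $N$ is bounded, and by (3) and (Ind) it satisfies full induction.

**Sets.** Use the usual interpretation of sets as coded well-founded graphs with a distinguished node, with bisimilarity as equality. By (3), induction along such graphs holds for all formulas, and the largest bisimulation between two graphs is coded. This gives Extensionality and Foundation. A bounded definable class of pointed graphs can be joined under a new root. With (3) and (4), this gives Pairing, Union, Separation and Collection. The graph of the usual order on $N$ gives Infinity and identifies $N$ with $\omega$. In particular $f$ is a set.

Now pass to $L[f]$. It satisfies $\mathsf{ZFC}^-$ and has a definable well-ordering. By Gödel's condensation argument, whenever an infinite cardinal $\lambda$ of $L[f]$ has a successor there, $\mathcal P(\lambda)$ exists there and has size $\lambda^+$. It remains to find enough cardinals when $T\ne T_0$.

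**Cardinals.** By (Min), the points $x\le d$ form a well-founded transitive graph. Each such $x$ therefore represents an ordinal $|x|=\{|y|:y<x,\ y\text{ a point}\}$.

Let $(a,b)=(a_i,b_i)$. Suppose that an ordinal $\lambda$ and its elements are uniformly definable from parameters below $a$. We claim:
$$L[f]\text{ contains no surjection from }\lambda\text{ onto }|b|.\tag{5}$$
Otherwise let $G$ be the least one, and choose $\delta<\lambda$ with $G(\delta)=|a|$. The condition "$y$ is a point below $b$ with $|y|=G(\delta)$" can be expressed by a pure formula in $y$, $b$ and a parameter below $a$. It holds of $a$. By (Hull) it holds of some $y<a$. But then $|y|<|a|$, a contradiction.

For $T_m$, apply (5) to $\lambda=\omega$ if $i=1$, and to $\lambda=|b_{i-1}|$ if $i>1$. The elements of $\lambda$ are given by numbers, or by points below $b_{i-1}$. It follows that $\aleph_m$ exists in $L[f]$.

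For ZFC, suppose that $L[f]$ has a largest cardinal $\lambda$. By (2), $\lambda$ has a code below $c$. Its elements are obtained by changing the distinguished node, so they also have codes below $c<a_1$. This contradicts (5). So $L[f]$ has no largest cardinal, and it satisfies Power Set.

In each case $L[f]$ satisfies $T$ and contains the descending sequence $f$. ∎

## 5. Finite refutations

A **refutation** is a finite tree labelled by finite sets $\Gamma$ of literals and negated normal formulas. A child carries the set of its parent together with the additions listed below. The variables $y,\bar y$ are fresh, and $u,p,v,\bar v$ are terms.

| Rule | Required in $\Gamma$ | Added at the children |
|---|---|---|
| Split | nothing | left: an atom $\alpha$; right: $\neg\alpha$ |
| Cut | nothing | left: $\varphi[\bar y]$; right: $\neg\varphi$ |
| Read | $\mathrm{Tr}(c,\langle\ulcorner\varphi\urcorner,u\rangle)$ | $\varphi(u)[\bar y]$, $\bar y<c$ |
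| Hull | $\varphi(p,b)[v]$, $p<a$, $v<b$ | $\varphi(p,b)[y]$, $y<a$ |

Each leaf has one of the following kinds.

| Leaf | Required in $\Gamma$ |
|---|---|
| Axiom | literals propositionally inconsistent with instances of base axioms |
| Clash | $\neg\varphi$, $\varphi[\bar v]$ |
| Write | $\neg\mathrm{Tr}(c,\langle\ulcorner\varphi\urcorner,u\rangle)$, $u<c$, $\varphi(u)[\bar v]$ |
| Ind | $N(v)$, $\alpha(0)$, $\neg\alpha(v)$, $\neg\iota$ |
| Min | $v<d$, $\Theta(v)$, $\neg\mu$ |

Here $\varphi$ is normal. In Read, Write and Hull it is pure before the displayed substitution. The formulas, terms and axiom instances used at a node count as part of the refutation. For $T_0$, Hull and Min are absent.

Let $\Gamma_0=\{0<w_1,\ w_1<w_2,\dots\}$, where $w_1w_2\cdots$ is the word for $T$. We count these literals among the axioms of $U$, as we did in Section 4.

**Lemma 5.1.** If $U$ is inconsistent, then $\Gamma_0$ has a refutation.

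*Proof.* Suppose not. If a set has no refutation, then for every applicable rule some child has none. So we can build an increasing sequence of irrefutable sets, starting with $\Gamma_0$, in which every rule instance that becomes applicable is eventually treated. Let $\Delta$ be the union. No finite subset of $\Delta$ is a leaf.

By Split, $\Delta$ decides each atom. It thus defines a structure on the terms, which satisfies the base axioms. By Cut and Clash,
$$\neg\varphi\notin\Delta\iff\varphi[\bar v]\subseteq\Delta\text{ for some terms }\bar v.\tag{6}$$
By induction on rank, a literal or negated normal formula is true exactly when it belongs to $\Delta$. Closure under Read and Hull, and the absence of Write, Ind and Min leaves, now give the remaining axioms of $U$. ∎

Irrefutability is $\Pi^0_1$, and (6) supplies the satisfaction relation directly. So the proof goes through in $\mathsf{WKL}_0$. Since $\mathsf{WKL}_0$ is $\Pi^0_2$-conservative over PRA [8, IX.3], the lemma is provable in PRA.

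## 6. From a refutation to a descending sequence

Fix a refutation of $\Gamma_0$. After replacing stray variables by $0$, every free variable at a node was introduced as a fresh variable on the path to that node. Choose $\ell\ge2$ at least as large as every rank used and as twice the number of leaves. Put $n=\ell+1$.

Let $f$ be an infinite $\sqsubset$-descending sequence. We describe a procedure that applies Copy and Count to the seed and moves down forever in $<$.

The procedure treats each negative formula as a conjecture. With the conjecture it stores a *task*, which says how to continue if the conjecture is refuted. These tasks lie lower in the pattern. When a conjecture is refuted, Copy carries the refuting data down to its task.

### 6.1 Objects and tasks

The **objects** over a pattern are generated from the natural numbers and the points by formal pairing. For objects, $u<x$ means that $x$ is a point and every point occurring in $u$ is below $x$. Interpret $N$ as the natural numbers. The numerical function symbols, including $f$, have their given meaning, and return $0$ on non-numerical arguments.

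A **table** is a finite set $S$ of pairs $(x,u)$ with $u<x$. It interprets $\mathrm{Tr}$. All base axioms are true for every pattern and table.

We allow objects as parameters in formulas and refutations, and identify closed terms with their values. Each rule instance then has particular points in the roles of $c,a,b,d$.

We define securings and tasks by simultaneous induction. Both are finite objects. Below, $\chi$ is a closed atom or a closed normal formula. For an atom, $\chi[\bar y]$ means $\{\chi\}$.

A set $\Gamma$ of closed formulas is **secured at** a point $x$ if its parameters are below $x$, its literals are true, and each $\neg\chi\in\Gamma$ has been assigned a task $K'$ waiting for $\chi$, with
$$\operatorname{top}K'<x,\qquad\operatorname{base}K'<_{\operatorname{rk}\chi}x.$$

A **task** $K$ consists of:

- a refutation $R$ with parameters;
- a chain $r_1<_\ell\dots<_\ell r_s$, its **reserve**, with $\operatorname{base}K=r_1$ and $\operatorname{top}K=r_s$;
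- a set $\Gamma$ secured at $r_1$.

The task is either **ready**, and the root of $R$ is $\Gamma$, or it is **waiting for $\chi$**, and the root is $\Gamma\cup\chi[\bar y]$. The reserve is distributed among the leaves from left to right. Each Ind leaf gets two consecutive points, and every other leaf gets one. We require:

- **(K1)** All parameters of $R$, and of $\chi$ if present, are below $r_1$.
- **(K2)** $c<_\ell r_1$ for the point $c$ of each Read or Write in $R$.
- **(K3)** $(a,b,r_i)$ is a triple, for each $i$ and the pair $(a,b)$ of each Hull in $R$.
- **(K4)** The two points of an Ind leaf are related by $<_n$. The point of a Min leaf has a pointer to the point $d$ of that leaf.

Two consequences will be used often. Every point occurring hereditarily in a securing at $x$ is below $x$. A set secured at $x$ is also secured at every $y$ with $x<_\ell y$.

**Lemma 6.1.** Apply Copy$(a,b,t,k)$ and extend its map $h$ to the objects below $t$. Enlarge the table by all $(hx,hu)$ with $(x,u)\in S$ and $x<t$.

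1. Literals with old parameters keep their truth values. Hence old tasks and securings remain valid.
2. The map $h$ sends tasks with top below $t$ to tasks, and securings at $x<t$ to securings at $hx$.
3. Suppose $\Delta$ is secured at $t$, and $\operatorname{rk}\chi<k$ for all $\neg\chi\in\Delta$. Then $h\Delta$ is secured at $t$. If $b=t$, it is also secured at $a$.

*Proof.* If an entry $(hx,hu)$ involves only old points, then $x$ and $u$ are fixed, so it is an old entry. With Lemma 2.1 this proves (1). It also shows that $(hx,hu)$ is in the new table exactly when $(x,u)$ is in the old one.

The map $h$ is injective, commutes with the function symbols, and preserves $<$ in both directions. So it preserves the truth value of every literal with parameters below $t$. All other conditions on tasks and securings are positive statements about the pattern, and (C1) preserves them. Induction gives (2). Then (3) follows from (2) and (C2). ∎

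### 6.2 States

A **state** consists of a pattern, a table and a ready task $K$. Each table entry must have the form $(x,\langle\ulcorner\varphi\urcorner,u\rangle)$ with $x<\operatorname{top}K$. It must also carry a **certificate**: objects $\bar v<x$ and a securing of $\varphi(u)[\bar v]$ at $x$.

Two conventions apply throughout.

- When we copy, we enlarge the table as in Lemma 6.1 and give new entries the copied certificates.
- When we pass to a task with a lower top $t'$, we discard all entries $(x,u)$ with $x\not<t'$. This affects no literal in a remaining securing, since those literals mention only points below $t'$.

The initial state consists of the seed, the empty table and the given refutation. Its constants are interpreted by the letters of the seed, and its reserve is an initial segment of $t_1,\dots,t_n$.

**Proposition 6.2.** From any state one can compute another, extending the pattern only by Copy and Count. Either the top decreases in $<$, or the top is unchanged and the refutation of the ready task becomes smaller.

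*Proof.* Let the ready task have refutation $R$, root $\Gamma$ and reserve $r_1,\dots,r_s$. We distinguish cases by the rule at the root.

**Split or Cut on $\chi$.** The left subtree has reserve $r_1,\dots,r_i$, and the right subtree has the rest. If $\chi$ is a true atom, continue with the left subtree.

Otherwise, the left subtree with its reserve and the securing of $\Gamma$ is a task waiting for $\chi$. Assign it to $\neg\chi$. Since $r_1<_\ell r_{i+1}$ and $r_i<r_{i+1}$, the set $\Gamma\cup\{\neg\chi\}$ is secured at $r_{i+1}$. Continue with the right subtree.

**Read.** The required atom is true, so it has a certificate with witnesses $\bar v<c$. By (K2), $\varphi(u)[\bar v]$ is secured at $r_1$. Substitute $\bar v$ for the fresh variables and continue with the child.

**Hull.** By (K3) we may apply Copy$(a,b,r_1,n)$. Its map $h$ fixes $p$ and $b$. Since $v<b$, we have $hv<a$. By Lemma 6.1(3), $\varphi(p,b)[hv]$ is secured at $r_1$. Substitute $hv$ for the fresh variable and continue with the child.

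In these three cases the refutation shrinks and the top does not increase. In the remaining cases $R$ is a leaf. Write $t=\operatorname{top}K$. Except at an Ind leaf, $t$ is also the base. We shall lower the top.

**Axiom.** This case cannot occur, because the base axioms and the literals of $\Gamma$ are true.

**Clash.** Let $K'$ be the task assigned to $\neg\varphi$. Put $a=\operatorname{base}K'$ and $k=\operatorname{rk}\varphi$. Then $a<_kt$, so we may apply Copy$(a,t,t,k)$.

By (K1), the parameters of $\varphi$ are below $a$, so they are fixed. Every negated formula in $\varphi[\bar v]$ has rank less than $k$. By Lemma 6.1(3), $\varphi[h\bar v]$ is secured at $a$. Also $h\bar v<a$.

Substituting $h\bar v$ for the waiting variables therefore makes $K'$ ready. Continue with it. Its top is below $t$.

**Write.** Let $\alpha$ be the atom $\mathrm{Tr}(c,\langle\ulcorner\varphi\urcorner,u\rangle)$. We want to make $\alpha$ true, so we must abandon every securing that relies on $\neg\alpha$.

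Consider all tasks waiting for $\alpha$ that occur hereditarily in $K$ or in a certificate. There is at least one, since $\neg\alpha\in\Gamma$. Choose one, $K'$, whose top is $<$-minimal. Then $c<\operatorname{top}K'<t$. Moreover:

> $(*)$ No secured set occurring hereditarily in $K'$, or in a certificate at a point below $\operatorname{top}K'$, contains $\neg\alpha$.

Indeed, the task assigned to such an occurrence of $\neg\alpha$ would have its top below $\operatorname{top}K'$.

By (K2) we may apply Copy$(c,t,t,\ell)$. Since $\varphi$ is pure and $u<c$, the formula $\varphi(u)$ is fixed. By Lemma 6.1(3), $\varphi(u)[h\bar v]$ is secured at $c$, and $h\bar v<c$. This is a certificate for $\alpha$.

Discard the entries at points not below $\operatorname{top}K'$, and add $\alpha$ to the table with this certificate. The only literal that becomes false is $\neg\alpha$. By $(*)$ it occurs in no securing within $K'$ or a remaining old certificate. It occurs in no new certificate either, because these mention only points strictly below $c$.

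Since $\alpha$ is now true, $K'$ becomes ready. Continue with it.

**Min.** The literals $0<v$ and $v<d$ are true, so $v$ is a point below $d$. By (K4) we may apply Count$(t,v)$. We get a point $t'<_nt$ with $t'\to v$. The old securing at $t$ is also a securing at $t'$.

The set
$$\{\neg\mu\}\cup\psi(v)[z]=\{\neg\mu,\ z<v,\ \Theta(z)\}$$
is a Min leaf, with $v$ in the role of $d$. With reserve $t'$, it gives a task waiting for $\psi(v)$. Assign this task to $\neg\psi(v)$.

Now both $\neg\mu$ and $\mu[v]$ are secured at $t$. Proceed as in the Clash case.

**Ind.** The reserve is $r<_nt$. Since the literals of $\Gamma$ are true, $v$ is a positive integer. Add the true atoms $N(i)$, $i<v$, to $\Gamma$, and split successively on $\alpha(1),\dots,\alpha(v-1)$. Every branch contains $\alpha(i)$ and $\neg\alpha(i+1)$ for some $i<v$, and so ends in a Clash with $\neg\iota$. We obtain a refutation $R'$ that uses only Split and Clash. Let $q$ be its number of leaves.

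Apply Copy$(r,t,t,n)$ $q$ times. By (C1) and (C2), the successive copies of $r$ satisfy
$$r^{(1)}<_\ell\dots<_\ell r^{(q)}<_\ell r.$$
Each old relation $x<_jr$ gives $x<_jr^{(1)}$. So the root of $R'$ is secured at $r^{(1)}$. Continue with $R'$ and the reserve $r^{(1)},\dots,r^{(q)}$. Its top is below $t$. ∎

A finite refutation can shrink only finitely often. Iterating Proposition 6.2 therefore lowers the top infinitely often. By Lemma 2.2 we obtain:

**Corollary 6.3.** From a refutation of $\Gamma_0$ one can compute $n$ and a procedure that turns each infinite $\sqsubset$-descending sequence $f$ into an infinite descending sequence in $O^n_T$. The resulting sequence is primitive recursive in $f$ and the refutation.

The conditions defining a state are decidable from $f$, so the verification uses only quantifier-free induction.

## 7. Proof of Theorem A

Part (1) was proved in Section 3.

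**Part (2).** Let $\gamma$ be the order type of $O_T$. By (1), $\gamma\le|T|$.

Suppose $T$ proves that $\sqsubset$ is a well-order. Proposition 4.1 and Lemma 5.1 give a refutation. For a finite $\sqsubset$-descending sequence $\sigma$, run the procedure with $\sigma$ in place of $f$, until it needs a value $f(i)$ with $i\ge|\sigma|$. This must happen, because $O^n_T$ is well-founded.

Each step evaluates finitely many terms. Its number of queries to $f$ has a bound that depends only on the state at the start of the step. Count the initial evaluation of terms as part of the first step. Assign to $\sigma$ the following quadruple, taken when the run stops:

1. the position in $O^n_T$ of the image of the current top;
2. the size of the current refutation;
3. the query bound for this step, minus the number of its queries already answered;
4. the number $i-|\sigma|$.

If $\sigma$ is properly extended, the quadruple decreases lexicographically. The tree of finite descending sequences has rank $\operatorname{otp}(\sqsubset)$. Hence $\operatorname{otp}(\sqsubset)\le\omega^3\cdot\gamma$, and so $|T|\le\omega^3\cdot\gamma$.

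The ordinals below $|T|$ are closed under $\beta\mapsto\omega^3\cdot\beta+1$. So $\gamma<|T|$ is impossible.

**Part (3).** In $\mathsf{ACA}_0$, each $\Pi^1_1$ sentence is uniformly equivalent to the well-foundedness of a primitive recursive linear order. If such a sentence is false and provable in $T$, then Proposition 4.1, Lemma 5.1 and Corollary 6.3 give a descending sequence in $O_T$.

Conversely, the $T$-proofs in Section 3 are constructed primitive recursively from $n$. So if all $\Pi^1_1$ theorems of $T$ are true, every $O^n_T$ is a well-order, and so is their sum.

**Part (4).** By (1), $T$ proves the stated induction principles. Suppose $T$ proves an arithmetical sentence $A$. By the argument for (3), there is an $n$ such that $\mathsf{ACA}_0$ proves $A$ from the well-foundedness of $O^n_T$. Any model of PA with transfinite induction along $O^n_T$, equipped with its definable sets, satisfies both hypotheses. So it satisfies $A$.

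**Part (5).** Omit $f$ and its axioms, and use $L$ in Proposition 4.1. That proposition is a primitive recursive translation of proofs. With Lemma 5.1, a contradiction in $T$ gives a refutation. The procedure of Section 6 then needs no oracle. ∎

## 8. The Bashicu matrix system

We use the standard version BM4 [6, Definition 1.1], numbering rows from $1$ and ignoring final rows of zeros.

Let $M$ be a matrix of natural numbers with columns $0,\dots,z$ and entries $M(x,j)$. Put $p_0(x)=x-1$ for $x>0$. Write $y<_jx$ if $y$ is reached from $x$ by applying $p_j$ one or more times. For $j\geq1$, the *parent* $p_j(x)$ is the greatest $y<_{j-1}x$ with $M(y,j)<M(x,j)$, if there is one. These relations make $M$ a pattern without triples or pointers.

If $z$ has no parent in any row $j\ge1$, then $M[q]$ is $M$ without its last column. Otherwise let $m$ be the greatest row in which $z$ has a parent, and put $r=p_m(z)$. The matrix $M[q]$ consists of the columns before $r$, followed by blocks $0,\dots,q$. Block $i$ has columns $x^i$ for $r\le x<z$, with entries
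$$M[q](x^i,j)=\begin{cases}M(x,j)+i\,\big(M(z,j)-M(r,j)\big)&\text{if }j<m\text{ and }r\le_jx,\\ M(x,j)&\text{otherwise.}\end{cases}$$
For $y<r$ put $y^i=y$.

Let $A_n$ be the $n$-row matrix with the two columns $(0,\dots,0)$ and $(1,\dots,1)$. BMS is the closure of the $A_n$ under all maps $M\mapsto M[q]$. It is ordered by reachability under these maps. This order is linear and agrees with the lexicographic order [6, Lemma 2.3 and Corollary 2.4]. Since $M[0]$ deletes the last column, BMS is closed under initial segments.

The next lemma is a form of [6, Lemma 2.5].

**Lemma 8.1.** In $M[q]$ we have $p_j(r^i)=p_j(z)^{i-1}$ if $i>0$ and $j<m$. In all other cases $p_j(x^i)=p_j(x)^i$, where both sides may be undefined.

*Proof.* We use induction on $j$. The case $j=0$ is clear. Let $j\geq1$, write $e$ for the entries in row $j$, and call the decreasing list of $<_{j-1}$-predecessors of a column its *chain*. The $<_j$-predecessors are the successive strict minima of $e$ along the chain, starting from the column itself.

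By induction, the chain of $x^i$ is the $i$-th copy of the chain of $x$, with one exception. If $j\le m$ and $r\le_{j-1}x$, then lists $W^{i-1},\dots,W^0$ are inserted after $r^i$. Here $W$ is the chain of $z$ down to $r$. Since $r<_jz$, each $w\in W$ satisfies $r\le_jw$, and so $e(w)\ge e(r)$.

If $r<_jx$, all entries on the chain from $x$ down to $r$ are increased by the same amount. The parent lies in that part of the chain, so it is preserved.

If $x=r$, $j<m$ and $i>0$, the entries at $r^i$ and on $W^{i-1}$ are those at $z$ and on $W$, all increased by the same amount. So the parent is $p_j(z)^{i-1}$.

In the remaining cases, the entries at $x$ and at its parent, if any, are unchanged, and no entry has decreased. The search for a parent reaches the inserted lists only if $e(r)\ge e(x)$. In that case they contain no entry smaller than $e(x)$. ∎

**Upper bound** (Hunter's argument). Fix $n$ and argue in $T_0$, inside $L$. The matrix $A_n$ has a realization by two members of the class $C$ of Lemma 3.1.

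Suppose $M$ has a realization and $m,r$ are defined. Apply Copy$(r,z,z,m)$ $q$ times. Send $x^i$ to the $(i+1)$-th copy of $x$ for $i<q$, and send $x^q$ to $x$. By Lemma 8.1 this is a homomorphism from $M[q]$ into the points below $z$. By Lemma 3.2, $M[q]$ has a realization entirely below the value of $z$. The same is trivial if $m$ is undefined.

So the least possible value of the last column decreases under expansion. Thus $T_0$, and hence $\mathsf Z_2$, proves that BMS is well-ordered below $A_n$.

**Lower bound.** We need a substitute for Lemma 2.2. Say that $M\in\mathrm{BMS}$ *covers* a point $t$ of a pattern if some homomorphism from $\{x:x\le t\}$ to $M$ sends $t$ to the last column.

**Lemma 8.2.** Suppose $M$ covers $t$. Apply one instance Copy$(a,t,t,k)$ some number $q\ge0$ of times, and let $t'<t$ in the resulting pattern. Then one can compute $M'<M$ that covers $t'$.

*Proof.* Let $g$ be the homomorphism. If $q=0$, cut $M$ off after $g(t')$. Assume $q>0$.

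We first arrange that $m=k$ and $r=g(a)$. We shall change only the last column, keeping $g(a)<_kz$ and keeping $p_j(z)$ for $j<k$. Note that $m\ge k$.

If $m>k$, or if $m=k$ and $r\ne g(a)$, replace $M$ by the initial segment of $M[1]$ ending at $r^1$. By Lemma 8.1, the new last column has parents $p_j(z)$ for $j<m$, and $p_j(r)$ for $j\ge m$. Both conditions persist; in the second case this is because $g(a)<_kr$. The tuple of parents of the last column decreases lexicographically, counting undefined as $-1$. So after finitely many replacements $m=k$ and $r=g(a)$.

Now we construct, after $i$ copies, a homomorphism $g_i:\{x:x<t\}\to M[i]$ such that
$$g_i(a)=r^i,\qquad x<_jt\ \Rightarrow\ g_i(x)\le_jp_j(z)^i\quad(j<k).\tag{7}$$
Take $g_0=g$. Let $\pi:M[i]\to M[i+1]$ move block $i$ to block $i+1$ and fix the other columns. For $j<k$, Lemma 8.1 gives
$$r^i\le_jp_j(z)^i<_jr^{i+1}\le_jp_j(z)^{i+1}.\tag{8}$$
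By that lemma and (8), $\pi$ is a homomorphism.

Put $g_{i+1}(x)=\pi g_i(x)$ on old points, and $g_{i+1}(hx)=g_i(x)$. These definitions agree on fixed points, whose images precede $r^i$. The relations (C1) are preserved because $M[i]$ is an initial segment of $M[i+1]$. The relations $hx<_ja$ of (C2), and condition (7) for $i+1$, follow from (7) and (8).

Finally, let $M'$ be the initial segment of $M[q]$ ending at $g_q(t')$. ∎

*Proof of Theorem B.* Run the procedure of Section 6 for $T_0$. There are no Hull or Min steps. Every step that extends the pattern applies a single instance of Copy, one or more times, with $b=t$ equal to the current top. It then lowers the top.

The initial top $t_s$ is covered by $A_{n+1}[s]$, whose columns form a $<_n$-chain. By Lemma 8.2, each decrease of the top yields a decrease in BMS. So Corollary 6.3 holds with BMS in place of $O^n_{T_0}$.

Together with the upper bound, the proofs of Theorem A(2) and A(3) now apply to BMS. The theories $T_0$ and $\mathsf Z_2$ have the same $\Pi^1_1$ theorems, by a primitive recursive translation of proofs. This gives the first two assertions. The last follows from Gödel's second incompleteness theorem. ∎
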